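\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{definition}
\newtheorem{rems}[teo]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\rsl}{\mathcal R(X,\sigma)}

\title{\bf Oscillator Lattices without Pinning:\\
Crystalline Ground States for Non-Convex Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Infinite oscillator lattices are known to have regular ground states on the resolvent algebra when every particle is tied to its site by an external force. Here this force is removed. The nearest neighbour potential may be any even polynomial with positive leading part, plus any even bounded continuous function. No convexity, monotonicity or small parameter is assumed. We prove that the mean square displacement in the ground state stays bounded in every dimension $d\ge2$. The limit states are therefore regular and break the symmetry of rigid displacements. For $d\ge3$ the same holds at all temperatures. For polynomial potentials these dimensions are optimal, and there is a ground state whose displacement correlations obey the phonon law $|k|^{-1+o(1)}$ in momentum space. The main step is a bound on slow local modes. It rests on the fact that rare fast excursions of a particle measure the midpoint of its neighbours.
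\end{abstract}

\section{Introduction}

The resolvent algebra of Buchholz and Grundling \cite{BG} reduces the construction of states of an infinite canonical system to one question. Limits of finite volume states always exist by compactness. What has to be decided is whether they are regular, or whether some canonical variables have escaped to infinity. In \cite[Sect.~7]{BG} this is settled for a chain of interacting oscillators, and in \cite{Bu} for lattices of any dimension. Both arguments depend on a harmonic potential which pins each particle to its site.

A crystal has no such potential. Its particles are held in place only by each other, and the energy does not change if all of them are displaced by the same vector. No regular state is invariant under these displacements. To prove regularity is thus to prove the spontaneous breakdown of a continuous symmetry. Harmonic crystals suggest that it occurs for $d\ge3$ at positive temperature and for $d\ge2$ in the ground state.

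For classical lattices the problem goes back to Brascamp, Lieb and Lebowitz \cite{BLL}. They treated uniformly convex potentials and conjectured that convexity is irrelevant. Later work covers degenerate convex potentials \cite{MP}, potentials which increase with the distance \cite{Se,BCS}, and perturbative regimes \cite{CDM,ABKM}. A double well of general shape lies outside all these classes. For quantum lattices, the standard route to continuous symmetry breaking is Gaussian domination \cite{FSS,DLS,DLP,AKKR}, which uses the bilinear form of the coupling. It also underlies the classic results on two-dimensional ground states \cite{NP,KLS}.

We solve the quantum problem for all even potentials of the form ``polynomial plus bounded''. The critical case is the ground state in two dimensions. There a bound $C|k|^{-2}$ on the displacement correlations is of no use, since it is not integrable. Nor could it be improved if the lattice had a frozen irregular pattern of displacements, or too many local modes of very low frequency. For a potential with many wells neither possibility is obviously absent. Our main technical result, Theorem~\ref{slow}, excludes both.

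The idea is as follows. In imaginary time a particle occasionally makes a fast excursion. How often it does so depends on the potential created by its neighbours. By watching one lattice plane for a long time one can therefore measure the time average of $q_{e}+q_{-e}$, where $\pm e$ are the two neighbours of the origin off the plane. Reflection positivity converts this into a bound on the time average of $q_e-q_{-e}$.

To pass from this local bound to long waves we use spectral representations along both the coordinate axes and the diagonals. Diagonal reflections go back to \cite{Sch,MMS}. Their use for comparing different momenta is taken from Aizenman and Duminil-Copin \cite[Sect.~5.3]{ADC}; see also \cite{Qiu}. In those works one needs to know that different finite volume approximations have a common limit. We have no such information and replace it by a comparison of free energies.

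In Sect.~\ref{states} we state the main results. Sect.~\ref{loops} introduces the path integral and its basic bounds. Slow modes are treated in Sect.~\ref{modes} and long waves in Sect.~\ref{waves}. After a short discussion, the proofs are given in Sect.~\ref{proofs}.

\section{Quantum crystals and their states}\label{states}

To each $x\in\Z^d$ we attach canonical operators $Q_x,P_x$ with $n\ge1$ components. Their finite real linear combinations $\phi(f)$ are labelled by a symplectic space $(X,\sigma)$. The resolvents $R(\lambda,f)=(i\lambda-\phi(f))^{-1}$ generate the resolvent algebra $\rsl$. A state is \emph{regular} if all resolvents are injective in its GNS representation; the $\phi(f)$ and the Weyl operators $e^{i\phi(f)}$ then exist there. The differences $Q_x-Q_y$ of nearest neighbours are called \emph{bond variables}.

Throughout, the potential $V:\R^n\to\R$ has the form
\begin{equation}\label{pot}
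V=V_0+W .
\end{equation}
Here $V_0$ is an even polynomial of degree $p\ge2$ whose homogeneous part $V_p$ of degree $p$ is strictly positive outside the origin, and $W$ is even, bounded and continuous. We adjust constants so that $V_0(0)=0$ and $V\ge0$. The class is invariant under dilations, so it is no restriction to put the particle mass equal to one.

On the torus $\Lambda=\Z^d/2L\Z^d$, and for a pinning strength $\mu>0$, let
\[
H_{L,\mu}=\sum_{x}\big(\tfrac12|P_x|^2+\mu|Q_x|^2\big)+\sum_{\{x,y\}}V(Q_x-Q_y),
\]
the last sum running over nearest neighbour bonds. Let $\omega_{L,\mu,\beta}$ be its Gibbs state at inverse temperature $\beta$, or its unique ground state if $\beta=\infty$. We identify $\Lambda$ with the cube $(-L,L]^d$ and extend these states to $\rsl$ in any manner.

With unbounded couplings one cannot expect the dynamics to preserve $\rsl$, cf.~\cite{Ka}. We therefore express equilibrium by the usual infinitesimal conditions \cite[Sect.~5.3]{BR}. Let $H$ be the formal Hamiltonian on $\Z^d$ with $\mu=0$. If $A$ is a finite linear combination of Weyl operators, then $[H,A]$ has only finitely many terms.

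\begin{defi}
Let $\omega$ be a regular state in which the momenta have finite second moments and the bond variables have moments of all orders. It is an equilibrium state of the unpinned crystal at $\beta<\infty$ if, for all $A$ as above,
\begin{equation}\label{eeb}
\beta\,\omega(A^*[H,A])\ \ge\ \omega(A^*A)\log\frac{\omega(A^*A)}{\omega(AA^*)} .
\end{equation}
It is an equilibrium state at $\beta=\infty$, or ground state, if $\omega(A^*[H,A])\ge0$ for all such $A$.
\end{defi}

\begin{teo}\label{main}
Let $V$ be as in \eqref{pot}. Assume that $d\ge2$ and $\beta=\infty$, or that $d\ge3$ and $0<\beta\le\infty$.
\begin{itemize}
\item[(i)] The mean square displacement is bounded uniformly in the pinning:
\[
\sup_{0<\mu\le1}\ \limsup_{L\to\infty}\ \omega_{L,\mu,\beta}(|Q_0|^2)<\infty .
\]
\item[(ii)] Let $\omega$ be any w*-limit point obtained by letting first $L\to\infty$ and then $\mu\to0$. Then $\omega$ is a regular, $\Z^d$-invariant equilibrium state of the unpinned crystal, with $\omega(Q_x)=0$ and $\omega(|Q_x|^2)<\infty$.
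\end{itemize}
\end{teo}

The rigid displacements $Q_x\mapsto Q_x+a$, $a\in\R^n$, are automorphisms of $\rsl$ by \cite[Prop.~3.7]{BG}, and they leave $H$ unchanged. They carry $\omega$ into a continuum of distinct equilibrium states.

For polynomial potentials we also find the exponent of the long wave fluctuations. We write $|k|$ for the maximum norm of $k\in\T^d=(-\pi,\pi]^d$. The \emph{displacement spectrum} of an invariant state $\omega$ is the measure $G$ with $\omega(Q_0\cdot Q_x)=\int e^{ikx}\,G(dk)$.

\begin{teo}\label{phonon}
Let $V$ in \eqref{pot} be a polynomial and let $d\ge2$. The unpinned crystal has a regular $\Z^d$-invariant ground state with $\omega(|Q_0|^2)<\infty$ whose displacement spectrum has a density on $0<|k|<1/10$ satisfying
\[
c\,|k|^{-1}\ \le\ G(k)\ \le\ C_\varepsilon\,|k|^{-1-\varepsilon}
\]
for some $c>0$ and every $\varepsilon>0$.
\end{teo}

By the $f$-sum rule, $n/2G(k)$ is the mean energy of a displacement wave of momentum $k$. This energy is therefore $|k|^{1+o(1)}$. No tuning of the polynomial can make it, for example, quadratic in $k$. The restrictions on the dimension are necessary:

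\begin{pro}\label{sharp}
Let $V$ be a polynomial. If $d=1$, or if $d=2$ and $\beta<\infty$, then $\liminf_{L}\omega_{L,\mu,\beta}(|Q_0|^2)\to\infty$ as $\mu\to0$.
\end{pro}

\section{Loops and reflections}\label{loops}

We add a weak auxiliary interaction, which will be needed in Sect.~\ref{waves} and removed at the end. Let $\Delta(k)=\sum_i2(1-\cos k_i)$, and denote the corresponding positive lattice Laplacian by $\Delta$ as well. Let $K(x-y)$ be the kernel of
\[
K=\sum_{j\ge2}2^{-j}(\Delta+j)^{-1}.
\]
Then $K(x)\ge0$ and $\sum_xK(x)\le1/4$. With $U(v)=\mu|v|^2+\kappa|v|^p$, put
\[
\Phi(q)=\sum_{\{x,y\}}V(q_x-q_y)+\sum_xU(q_x)+\kappa\sum_{x,y}\big(\delta_{xy}-K(x-y)\big)\,q_x\cdot q_y
\]
and $H_\Lambda=\frac12\sum|P_x|^2+\Phi(Q)$. For $\kappa=0$ this is $H_{L,\mu}$.

Fix $b\in(0,1]$. The parameters will always be \emph{admissible}, which means
\[
b\le\beta<\infty,\qquad 0<\mu\le1,\qquad 0\le\kappa\le\mu^p,\qquad L\ge L_0(\mu),
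\]
with $L_0(\mu)$ sufficiently large. Constants $c,C>0$ may depend on $d,n,V,b$ and on their subscripts, but not otherwise on the admissible parameters.

By the Feynman--Kac formula the Gibbs state of $H_\Lambda$ is described by a probability measure on continuous $\beta$-periodic loops $q_x(\tau)$, with formal density $e^{-S}$, where
\[
S(q)=\int_0^\beta\big(\tfrac12|\dot q|^2+\Phi(q)\big)\,d\tau .
\]
Differences $S(q+h)-S(q)$ are understood in the sense of the Cameron--Martin formula. We write $\ev{\,\cdot\,}$ and $\|\cdot\|_r$ for expectations and $L^r$-norms in this measure. The letter $\eta$ stands for a bond variable $q_x-q_y$.

\begin{pro}\label{basic}
For admissible parameters the following hold.
\begin{itemize}
\item[(i)] Let $\theta$ be the reflection in a coordinate hyperplane through sites. Then $\ev{F\,\theta F}\ge0$ for real $F\in L^2$ depending on one closed half of $\Lambda$.
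\item[(ii)] $\ev{\exp\int g\cdot dq}\le\exp\frac12\int|g|^2d\tau$ for every step function or smooth periodic function $g$ with values in $(\R^n)^\Lambda$.
\item[(iii)] The energy and the free energy per site are bounded in modulus by $C$.
\item[(iv)] There is a constant $\lambda>0$ such that, for all intervals $I$ of length $b$ and all $s>0$,
\[
\Big\langle\exp\lambda\int_I\big(|\eta|^p+U(q_x)\big)d\tau\Big\rangle\le C,\qquad
\Big\langle\exp s\big(|\eta(\tau)|+\sqrt\mu\,|q_x(\tau)|\big)\Big\rangle\le C_s .
\]
\end{itemize}
\end{pro}

For frequencies $\nu\in(2\pi/\beta)\Z$ put $z^\nu_x=\beta^{-1}\int_0^\beta e^{i\nu\tau}q_x(\tau)\,d\tau$. Define positive measures $G_\nu$ on the dual group of $\Lambda$, regarded as a subset of $\T^d$, by
\[
\re\ev{\overline{z^\nu_0}\cdot z^\nu_x}=\int e^{ikx}\,G_\nu(dk).
\]
Then $G=\sum_\nu G_\nu$ is the displacement spectrum. Let $dk$ be the normalized Haar measure of the dual group, or of $\T^d$ after the limit $L\to\infty$. Expanding (ii) to second order gives $G_\nu\le n\beta^{-1}\nu^{-2}\,dk$, and hence
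\begin{equation}\label{high}
\sum_{|\nu|>1/T}G_\nu\ \le\ C\,T\,dk,\qquad T>0 .
\end{equation}
So only low frequencies can destroy the order.

\section{Slow local modes}\label{modes}

In this section $d\ge1$ is arbitrary. Let $e=e_1$ be the first unit vector. We write $M_TF=T^{-1}\int_0^TF(t)\,dt$ for time averages and put
\[
m(T)=\|M_T(q_e-q_{-e})\|_2^2 .
\]

\begin{teo}\label{slow}
Let $2\le T\le\beta$.
\begin{itemize}
\item[(i)] For every $V$ as in \eqref{pot} one has $m(T)\le C(\log T)^{-\gamma}+C\kappa$, where $\gamma=\frac{2p+4}{2p+3}>1$.
\item[(ii)] If $V$ is a polynomial, then $m(T)\le C_\varepsilon(T^{-1+\varepsilon}+\kappa)$ for every $\varepsilon>0$.
\end{itemize}
\end{teo}

\begin{rems}
(a) Put $\kappa=0$ and let $\beta\to\infty$. If $\Omega$ is the ground state vector, the theorem bounds the spectral weight of $(Q_e-Q_{-e})\Omega$ at excitation energies below $E\le\frac12$ by $C|\log E|^{-\gamma}$, respectively by $C_\varepsilon E^{1-\varepsilon}$. The bounds are uniform in the volume and the pinning.

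(b) The two sites are at distance two, so a static distortion of period two is not excluded. The inequality $\gamma>1$ is exactly what is needed for $d=2$.
\end{rems}

The proof uses two lemmas. Let $\Pi=\{x_1=0\}\cup\{x_1=L\}$ be the fixed set of the reflection $x_1\mapsto-x_1$, and let $\eta^\pm=q_0-q_{\pm e}$. A square integrable function of the loops $q_x$, $x\in\Pi$, will be called a \emph{plane function}. Let $S_\Pi$ consist of those terms of $S$ which involve only sites of $\Pi$.

Given a continuous piecewise linear $h:\R\to\R^n$ with support in $[0,\delta]$, $\delta\le b$, let $q+h_t$ be the configuration in which $h(\,\cdot-t)$ is added to the loop at the origin. The terms of $S-S_\Pi$ then change by
\begin{equation}\label{X}
X_t=\int_0^\delta\sum_\pm\big[V(\eta^\pm(t+\tau)+h(\tau))-V(\eta^\pm(t+\tau))\big]d\tau+X_t^K ,
\end{equation}
where $X^K_t=-2\kappa\int_0^\delta h(\tau)\cdot\sum_{y\notin\Pi}K(y)q_y(t+\tau)\,d\tau$.

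\begin{lem}\label{probe}
\begin{itemize}
\item[(i)] For every $\R^n$-valued plane function $F$ one has $m(T)\le\|M_T(\eta^++\eta^-)-F\|_2^2$.
\item[(ii)] Let $u_t=\exp(S_\Pi(q)-S_\Pi(q-h_t))$, which is a plane function, and $\zeta_t=e^{-X_t}-u_t$. Let $\zeta'_t$ be defined likewise from a second function $h'$ supported in $[0,\delta]$. Then $\ev{\zeta_t\,\zeta'_{t'}}=0$ if $t$ and $t'$ have distance greater than $\delta$ modulo $\beta$. In particular $\|M_T\zeta\|_2^2\le2\delta T^{-1}\|\zeta_0\|_2^2$ for $T\le\beta$.
\end{itemize}
\end{lem}

Thus $e^{-X_t}$ can be read off from the plane, up to a noise which averages out. The task is to approximate $\eta^++\eta^-$ by combinations of such exponentials without making the noise too large. For polynomial potentials the approximation can be carried to arbitrary order, because of the following fact.

\begin{lem}\label{smooth}
Let $V$ be a polynomial and let $A_1,\dots,A_r$ be fixed polynomials in bond variables. Then $\ev{A_1(\tau_1)\cdots A_r(\tau_r)}$ is smooth in the region $\tau_1<\dots<\tau_r<\tau_1+\beta$. Each of its partial derivatives is bounded there, uniformly in the admissible parameters.
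\end{lem}

\section{Long waves}\label{waves}

The contribution of the frequency $\nu$ to the variance of $q_e-q_{-e}$ is
\[
g_\nu=\int4\sin^2k_1\ G_\nu(dk).
\]
Different frequencies are orthogonal, and $M_T$ multiplies the frequency $\nu$ by a factor of modulus $|\sin(\nu T/2)/(\nu T/2)|$. Hence
\begin{equation}\label{gsum}
\sum_\nu g_\nu\le C,\qquad \sum_{|\nu|\le1/T}g_\nu\le2\,m(T).
\end{equation}
The next result shows that these local quantities control the long waves, one frequency at a time.

\begin{pro}\label{ir}
Let $d\ge2$ and $\kappa>0$, and let $G_\nu$ be a weak limit point of the finite volume measures as $L\to\infty$. On the set $0<|k|<1/10$,
\[
G_\nu\le C\,g_\nu\,|k|^{-2}\,dk,
\]
where $C$ depends only on $d$.
\end{pro}

The constant does not depend on $\kappa$. The auxiliary interaction serves only to make the limit reflection positive, at the level of two-point functions, also for the diagonal hyperplanes. The point $k=0$ needs a separate argument.

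\begin{lem}\label{atom}
Fix $\mu$. Let $G^{(j)}$ be weak limit points of $G$ as $L\to\infty$, at parameters $\kappa_j\to0$ and $\beta_j\ge b$. Then no weak limit point of the $G^{(j)}$ has an atom at $k=0$.
\end{lem}

In the opposite direction there is a version of Bogoliubov's inequality.

\begin{lem}\label{lower}
If $V$ is a polynomial, then $G_\nu\ge c\,\beta^{-1}(\nu^2+\Delta(k)+\mu)^{-1}\,dk$.
\end{lem}

\section{Discussion}

The pinning potential in the lattice models of \cite{BG,Bu} can thus be traded for confining forces between the particles, of essentially arbitrary shape. For polynomial forces, the dimensions in which the displacements stay bounded and the exponent of the long wave fluctuations are those of the harmonic crystal.

The method needs the same even potential on all bonds, so it does not cover strained lattices or general central forces. The pinning is removed after the thermodynamic limit, and we make no claim about unpinned finite boxes. Theorem~\ref{phonon} concerns one ground state, and we do not know whether its $\varepsilon$ can be dropped. The question of uniqueness of the ground state, raised in \cite{BG}, is not addressed.

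\section{Proofs}\label{proofs}

\subsection*{Proof of Proposition \ref{basic}}

(i) The fixed set of $\theta$ separates the torus into two open halves which are not joined by any bond. Given the loops on the fixed set, the single site and nearest neighbour terms make the halves independent with mirror image laws. For the same reason the Gaussian field with covariance $(\Delta+j)^{-1}$ is reflection positive. So the matrix $K(x-\theta y)$, with $x,y$ in one open half, is positive semidefinite. The only remaining factor which couples the halves is
\[
\exp\Big(2\kappa\sum_{x,y}K(x-\theta y)\int q_x\cdot q_{\theta y}\,d\tau\Big).
\]
Its power series is a sum of positive definite kernels, and (i) follows.

(ii) Let $g$ be constant on the intervals of a partition of mesh $\beta/N$, and put $A=e^{-\beta|P|^2/4N}e^{-\beta\Phi/2N}$. Insert the factor $\exp(\int g\cdot dq-\frac12\int|g|^2)$ into the Trotter approximation of the partition function. This merely translates the heat kernels, so the result is $\Tr\prod_{j=1}^N(A^*T_jA)$ with unitary $T_j$. By H\"older's inequality it is at most $\Tr(A^*A)^N$. Under refinement of the partition the latter tends to $\Tr e^{-\beta H_\Lambda}$, and Fatou's lemma gives the claim. General $g$ follow by approximation and Fatou's lemma again.

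(iii) Let $B=2^{d-1}\lambda\sum|\eta|^p+2^d\lambda\sum U(q_x)$, summed over all bonds and sites. For small $\lambda$,
\[
\Phi-B\ge c\sum|\eta|^2+\tfrac12\mu\sum|q_x|^2-C|\Lambda| .
\]
The harmonic crystal on the right has frequencies $\varpi(k)=(\mu+2c\Delta(k))^{1/2}$ and partition function $\prod_k(2\sinh(\beta\varpi(k)/2))^{-n}$. Now $\log\Delta$ is integrable, and the mode $k=0$ is harmless for $L\ge L_0(\mu)$. Using a product trial vector for the lower bound, we obtain
\begin{equation}\label{Z}
e^{-C\beta|\Lambda|}\le\Tr e^{-\beta H_\Lambda}\le\Tr e^{-\beta(H_\Lambda-B)}\le e^{C\beta|\Lambda|},\qquad\beta\ge b/2 .
\end{equation}
This bounds the free energy. The energy is bounded by convexity of $\log\Tr e^{-\beta H_\Lambda}$ on $[\beta/2,\beta]$.

(iv) We use the chessboard estimate \cite{FILS,Bi}, which is a consequence of (i). It states that $\ev F^{|\Lambda|}\le\ev{\prod F_c}$ for $F\ge0$ depending on the vertices of a unit cube, where the $F_c$ are the reflected copies of $F$ in all $|\Lambda|$ unit cubes. Take $F=\exp\lambda\int_I(\sum|\eta|^p+\sum U(q_x))$, summed over the edges and vertices of the cube. Then $\prod F_c=\exp\int_IB$. By H\"older's inequality and \eqref{Z},
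\[
\Big\langle\exp\int_IB\Big\rangle=\frac{\Tr e^{-b(H_\Lambda-B)}e^{-(\beta-b)H_\Lambda}}{\Tr e^{-\beta H_\Lambda}}
\le\Big(\frac{\Tr e^{-\beta(H_\Lambda-B)}}{\Tr e^{-\beta H_\Lambda}}\Big)^{b/\beta}\le e^{C|\Lambda|}.
\]
This proves the first bound. For the second, let $\xi$ be $\eta$ or $\sqrt\mu\,q_x$, let $\tau\in I$, and write
\[
\xi(\tau)=b^{-1}\int_I\xi(t)\,dt+b^{-1}\int_I(\xi(\tau)-\xi(t))\,dt .
\]
The first term has bounded exponential moments of all orders by the first bound. So has the second, by (ii) and Jensen's inequality.

\subsection*{Proof of Lemma \ref{probe}}

(i) Put $Y=M_T\eta^+-F/2$. Since $\ev{Y\cdot\theta Y}\ge0$, we have $\|Y-\theta Y\|_2\le\|Y+\theta Y\|_2$. This is the claim.

(ii) By Proposition~\ref{basic}(ii) and (iv), $u_t$ and $e^{-X_t}$ have moments of all orders. Let $F\in L^2$ be invariant under $q\mapsto q+h_t$. Formally $u_te^{-S}=\exp(-(S-S_\Pi)(q)-S_\Pi(q-h_t))$, and the substitution $q\mapsto q+h_t$ turns this into $e^{-X_t}e^{-S}$. The Cameron--Martin formula therefore gives $\ev{u_tF}=\ev{e^{-X_t}F}$. We may take $F=\zeta'_{t'}$, which depends only on the loops during $[t',t'+\delta]$.

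\subsection*{Proof of Theorem \ref{slow}(i)}

\emph{Step 1: a combination of translates of $V$ is almost linear.}
The partial derivatives of $V_p$ of order $p-1$ span all linear forms. Otherwise they would have a common zero $v\ne0$, and Euler's identity would give $V_p(v)=0$. So there is an $\R^n$-valued differential operator $D$ with constant coefficients, homogeneous of order $p-1$, such that $DV_0(\eta)=\eta$. Let $\varphi$ be an even test function of integral one supported in the unit ball, and let $\rho=-D\varphi$. This function is odd. For $\ell\ge1$ put
\[
V_\ell(\eta)=\int\rho(a)\,V(\eta+\ell a)\,da .
\]
By partial integration the contribution of $V_0$ is exactly $\ell^{p-1}\eta$. The contribution of $W$ is odd and smooth, and its derivatives of order $j$ are bounded by $C_j\ell^{-j}$. Hence
\begin{equation}\label{lin}
|V_\ell(\eta)-(\ell^{p-1}+B_\ell)\eta|\le C\ell^{-3}|\eta|^3
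\end{equation}
for a matrix $B_\ell$ of norm at most $C/\ell$.

Put $\tilde\rho=\rho-\sum_i\partial_i(a_i\rho)$. For smooth $f$ one has $(1+a\cdot\nabla)\int_0^1f(sa)\,ds=f(a)$. It follows by approximation that, for all continuous $f$,
\begin{equation}\label{inv}
\int\tilde\rho(a)\int_0^1f(sa)\,ds\,da=\int\rho(a)f(a)\,da .
\end{equation}

\emph{Step 2: excursions.}
Let $\vartheta(s)=\max(0,1-|2s-1|)$. The values of this tent function on $[0,1]$ are uniformly distributed in $[0,1]$. For large $\ell$ and $|a|\le1$ we apply Lemma~\ref{probe} with
\[
h(\tau)=\ell a\,\vartheta(\tau/\delta),\qquad\delta=\ell^{-2p-1}.
\]
Put $y(\tau,v)=\sum_\pm[V(\eta^\pm(\tau)+v)-V(\eta^\pm(\tau))-V_0(v)]$ and
\[
\tilde X_t=X_t-2\int V_0(h)\,d\tau=\delta\int_0^1y(t+\delta s,\ell a\vartheta(s))\,ds+X^K_t .
\]
The subtracted constant is bounded, as $\delta\ell^p\le1$. Since $\kappa\le\mu$, Proposition~\ref{basic}(iv) gives
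\begin{equation}\label{XK}
\|X^K_t\|_r\le C_r\sqrt\kappa\,\delta\sup|h|,
\end{equation}
and $X_t^K$ has bounded exponential moments of all orders. For $|v|\le\ell$ and any $\alpha>0$,
\[
|y(\tau,v)|\le C\sum_\pm\big(1+\ell^{p-1}|\eta^\pm|+\ell|\eta^\pm|^{p-1}\big)
\le\sum_\pm\big(\alpha|\eta^\pm|^p+C_\alpha\ell^{p-1}(1+|\eta^\pm|)\big).
\]
The first inequality gives $\|y\|_r\le C_r\ell^{p-1}$ and $\|\tilde X_t\|_r\le C_r\delta\ell^{p-1}$. The second, with $\alpha$ small, gives $\|\exp|\tilde X_t|\|_4\le C$ by Proposition~\ref{basic}(iv) and the inequalities of H\"older and Jensen. Consequently
\begin{equation}\label{taylor}
\|e^{-\tilde X_t}-1+\tilde X_t\|_2\le C\delta^2\ell^{2p-2}.
\end{equation}

Next we bound the noise. The kinetic part of $\log u_t$ is $\int\dot h_t\cdot dq_0-\frac12\int|\dot h|^2$, and $\int|\dot h|^2\le4\ell^2/\delta$. The potential part is at most
\[
\int_t^{t+\delta}\Big[\alpha\Big(\sum|\eta|^p+U(q_0)\Big)+C_\alpha\ell^p+2\kappa\ell\Big(|q_0|+\sum_xK(x)|q_x|\Big)\Big]d\tau ,
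\]
where the first sum runs over the bonds in $\Pi$ at the origin. So Proposition~\ref{basic}(ii) and (iv) give $\|\zeta_0\|_2\le\exp(C\ell^2/\delta)=\exp(C\ell^{2p+3})$.

\emph{Step 3: averaging.}
By \eqref{taylor} and Lemma~\ref{probe}(ii), the $L^2$-distance of $M_T\tilde X$ from the plane functions is at most $C\delta^2\ell^{2p-2}+T^{-1/2}\exp(C\ell^{2p+3})$. A time shift by $\delta s$ changes $M_Ty$ by at most $2\delta\|y\|_2/T$. Divide by $\delta$, and use \eqref{XK} and $\delta\ell^{2p-2}=\ell^{-3}$. We find that $\int_0^1M_T\,y(\,\cdot\,,\ell sa)\,ds$ has distance at most
\[
E=C\big(\ell^{-3}+T^{-1/2}\exp(C\ell^{2p+3})+\sqrt\kappa\,\ell\big)
\]
from the plane functions, uniformly in $a$.

Now integrate against $\tilde\rho(a)$. By \eqref{inv} and $\int\rho=0$, the result is $M_T(V_\ell(\eta^+)+V_\ell(\eta^-))$ up to a constant. Hence \eqref{lin} and Lemma~\ref{probe}(i) give $m(T)^{1/2}\le C\ell^{1-p}E$ for large $\ell$. Choose $\ell^{2p+3}=c\log T$ with $c$ small. Then $m(T)\le C\ell^{-2p-4}+C\kappa$, which is the claim for large $T$. For bounded $T$ it follows from $m(T)\le C$.

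\subsection*{Proof of Lemma \ref{smooth}}

Call an operator \emph{controlled} if it is a linear combination of monomials in the components of the $P_x$, the bond variables and the $\sqrt\mu\,Q_x$, where the degree and the sum of the moduli of the coefficients are bounded uniformly in the admissible parameters. Since $\kappa\le\mu^p$ and $K$ is summable, every partial derivative of $\Phi$ of order at least one is controlled. Hence $[H_\Lambda,\,\cdot\,]$ maps controlled operators to controlled operators.

The correlation function is the normalized trace of a product of the $A_i$ and of operators $e^{-sH_\Lambda}$, where the $s>0$ are the successive time differences. By the Feynman--Kac formula these operators have Schwartz kernels. So we may differentiate, and $\partial/\partial\tau_i$ replaces $A_i$ by $\pm[H_\Lambda,A_i]$. It remains to bound such traces when the $A_i$ are controlled. By the commutation relations we may assume that $A_i$ is a monomial $B_i$ in the bond variables and the $\sqrt\mu\,Q_x$, multiplied by a monomial in the momenta. The latter is a derivative of $e^{ia_i\cdot P}$ at $a_i=0$.

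In the path integral, $e^{ia_i\cdot P}$ makes the loop jump by $a_i$ at time $\tau_i$. Let $\varsigma$ be the $\beta$-periodic function equal to $\max(0,1-\tau/b)$ on $[0,\beta)$. The discontinuous loops are $q+h$, with $q$ continuous and $h=\sum_ia_i\varsigma(\,\cdot-\tau_i)$. Apply the Cameron--Martin formula between the jumps. The normalized trace becomes
\[
\Big\langle\exp\Big(-\int\dot h\cdot dq-\tfrac12\int|\dot h|^2-\int[\Phi(q+h)-\Phi(q)]\Big)\prod_iB_i\big((q+h)(\tau_i)\big)\Big\rangle ,
\]
where $\dot h$ is the derivative away from the jumps. Any derivative at $a=0$ is a bounded combination of expectations of products of the following factors: controlled functions of $q$, their integrals against bounded weights over intervals of length at most $b$, and the variables $\int\dot\varsigma(\,\cdot-\tau_i)\,dq_x$. All these have uniformly bounded moments by Proposition~\ref{basic}(ii) and (iv).

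\subsection*{Proof of Theorem \ref{slow}(ii)}

Fix $a\in\R^n$ and an integer $N\ge1$; constants may depend on both. Put $Y_j=\sum_\pm(a\cdot\nabla)^jV(\eta^\pm)$. Take $h(\tau)=v\,a\,\vartheta(\tau/\delta)$ in \eqref{X}, with $v\in\R$, and define
\[
Z_t(\delta)=\delta^{-1}\,\partial_v^{\,p-1}e^{-(X_t-X^K_t)}\big|_{v=0}.
\]
This is a fixed linear combination of the terms
\[
\delta^{r-1}\prod_{i=1}^r\int_0^1\vartheta(s_i)^{j_i}\,Y_{j_i}(t+\delta s_i)\,ds_i,\qquad j_i\ge1,\quad j_1+\dots+j_r=p-1 .
\]
It is bounded in $L^2$ and extends continuously to $\delta=0$, with $Z_t(0)=-Y_{p-1}(t)/p$.

\emph{For $\delta>0$ the average of $Z(\delta)$ is close to a plane function.} By \eqref{XK}, $Z_t(\delta)$ differs from $\delta^{-1}\partial_v^{\,p-1}(u_t+\zeta_t)|_{v=0}$ by at most $C\sqrt\kappa$ in $L^2$. The coefficient of $v^j$ in $\log u_t$ is $O(\delta^{-j/2})$ in every $L^r$. So $\partial_v^{\,p-1}\zeta_t|_{v=0}$ has norm at most $C\delta^{-(p-1)/2}$. The orthogonality in Lemma~\ref{probe}(ii) is preserved by differentiation. Thus the squared distance of $M_TZ(\delta)$ from the plane functions is at most
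\begin{equation}\label{noise}
C\delta^{-p}T^{-1}+C\kappa .
\end{equation}

\emph{Extrapolation to $\delta=0$.} For $N\delta\le b$ form the finite difference
\[
Z^*_t=\sum_{l=0}^N(-1)^l\binom Nl Z_t(l\delta).
\]
Let $t,t'$ have distance greater than $N\delta$ modulo $\beta$, and consider $\ev{Z_t(\delta_1)Z_{t'}(\delta_2)}$. For almost all values of the integration variables, the times $t+\delta_1s_i$ and $t'+\delta_2s'_i$ are distinct, and their cyclic order does not depend on $\delta_1,\delta_2\in(0,N\delta]$. By Lemma~\ref{smooth} this function of $\delta_1,\delta_2$ has bounded derivatives of every order. Its $N$-th difference in both variables therefore satisfies $|\ev{Z^*_tZ^*_{t'}}|\le C\delta^{2N}$. For the other pairs $t,t'$ we use the bound $C$. This gives
\[
\|M_TZ^*\|_2^2\le C\delta^{2N}+C\delta/T .
\]

Together with \eqref{noise} for $\delta,2\delta,\dots,N\delta$, it follows that the squared distance of $M_TY_{p-1}$ from the plane functions is at most $C(\delta^{2N}+\delta^{-p}T^{-1}+\kappa)$. Now $Y_{p-1}$ is the linear form $(a\cdot\nabla)^{p-1}V_p$ evaluated at $\eta^++\eta^-$. By polarization and Step 1 above, finitely many of these forms span all linear forms. So Lemma~\ref{probe}(i) gives the same bound for $m(T)$. With $\delta=(b/N)T^{-1/(2N+p)}$ we get $m(T)\le C(T^{-2N/(2N+p)}+\kappa)$, and $N$ is arbitrary.

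\subsection*{Proof of Proposition \ref{ir}}

Let $\theta$ be a coordinate or diagonal reflection of $\Z^d$ fixing the origin. Call a finite positive measure $G'$ on $\T^d$ \emph{$\theta$-positive} if it is even and $\theta$-invariant, and if the matrix $\int e^{ik(y-\theta x)}G'(dk)$, with $x,y$ in a closed half space of $\theta$, is positive semidefinite. By Proposition~\ref{basic}(i), $G_\nu$ has this property for the coordinate reflections. It is also invariant under all symmetries of the cube.

\emph{Step 1: coordinate directions.}
Let $G'$ be positive for $x_1\mapsto-x_1$. For a trigonometric polynomial $w$ in $k_2,\dots,k_d$ put $c_j=\int e^{ijk_1}|w|^2\,dG'$. This sequence is bounded and even, and $(c_{i+j})_{i,j\ge0}$ is positive semidefinite. By Hamburger's theorem $c_j=\int_{-1}^1t^{|j|}d\varrho(t)$ for a positive measure $\varrho$. So on $0<k_1<\pi$ the marginal of $|w|^2G'$ is a mixture of the densities
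\[
\frac{2(1-t^2)}{(1+t)^2(1-\cos k_1)+(1-t)^2(1+\cos k_1)},\qquad|t|<1 .
\]
The value of such a density at a point of $(r,\pi/2)$ is at most $Cr^{-2}$ times its value at any point of $(0,\pi/2)$. Let $\varphi\ge0$ be continuous with support in $\{r<k_1<\pi/2\}$, and let $\varphi'$ be a translate of $\varphi$ along $e_1$ with support in $\{0<k_1<\pi/2\}$. Approximating $\varphi$ by sums of products $f(k_1)|w|^2$ with $f\ge0$, we obtain
\begin{equation}\label{axis}
\int\varphi\,dG'\le Cr^{-2}\int\varphi'\,dG' .
\end{equation}

\emph{Step 2: diagonal directions.}
From now on $\theta$ exchanges $x_1$ and $x_2$. Let $G'$ be $\theta$-positive, and lift it along the double covering $(s,s')\mapsto(k_1,k_2)=(s'+s,s'-s)$. The Fourier coefficient of the lift at $(i,j)=(x_1-x_2,x_1+x_2)$ is that of $G'$ at $(x_1,x_2)$, and the coefficients with $i+j$ odd vanish. The matrix which tests positivity of the lift under $i\mapsto-i$ thus splits into two blocks, according to the parity of $i+j$. Each is a copy of the matrix for $G'$. So Step 1 applies to the lift. On
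\[
O=\{\,1/2<k_1<2,\ \ |k_j|<1/4\text{ for }j\ge2\,\}
\]
we have $1/8<(k_1-k_2)/2<9/8$. Hence there is an absolute constant $C_0$ such that
\begin{equation}\label{diag}
\int\varphi\,dG'\le C_0\int\varphi'\,dG'
\end{equation}
whenever $\varphi\ge0$ is continuous, $\varphi'$ is a translate of $\varphi$ along $e_1-e_2$, and both are supported in $O$.

\emph{Step 3: inequality \eqref{diag} holds for $G_\nu$.}
Let $\Psi$ be the average of $C_0\varphi'-\varphi$ over the group generated by $\theta$ and $k\mapsto-k$. We must show $\int\Psi\,dG_\nu\ge0$. Put $k_\parallel=(k_1+k_2,k_3,\dots,k_d)$. Unless $k_1+k_2=\pi$ modulo $2\pi$, the pair $(k_\parallel,\Delta(k))$ determines $k$ up to $\theta$. Since $\Psi$ vanishes on the exceptional set, it is a continuous function of $(k_\parallel,\Delta(k))$.

The functions $(t+j)^{-1}$, $j\ge2$, span a dense subspace of $C[0,4d]$. Indeed, the Cauchy transform of a measure annihilating them is analytic at infinity, and its zeros accumulate there. So for $\alpha>0$ there are real even trigonometric polynomials $w_j$ such that
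\[
\Psi\ \le\ \Psi_\alpha:=\sum_{j=2}^J\frac{w_j(k_\parallel)}{\Delta(k)+j}\ \le\ \Psi+\alpha .
\]
Regard $\Psi_\alpha$ as a convolution operator and put $S_t=S+t\,(z^\nu,\Psi_\alpha z^\nu)$. We consider this action both on $\Lambda$ and on the torus $\Lambda'$ with periods $L(e_1\pm e_2)$ and $Le_j$, $j\ge3$. The last term of $\Phi$ contributes $\kappa\beta\sum_{\nu'}(z^{\nu'},(1-K)z^{\nu'})$ to $S$. Since $\kappa>0$, we can fix $t>0$ so small that
\[
\kappa\beta(1-K)+t\Psi_\alpha\ge0,\qquad v_j:=\kappa\beta2^{-j}-tw_j\ge0\quad(2\le j\le J).
\]

On $\Lambda'$ the reflection $\theta$ fixes the layers $x_1-x_2\in\{0,L\}$ pointwise, and these separate the torus. In the frequency $\nu$ the operator $(\Delta+j)^{-1}$ enters $-S_t$ with the coefficient $v_j$. The operator $v_j^{1/2}$ is a combination of translations parallel to the mirror, so $v_j(\Delta+j)^{-1}$ is again positive across the mirror. The proof of Proposition~\ref{basic}(i) thus shows that $S_t$ defines a reflection positive measure on $\Lambda'$. Denote its spectral measure at frequency $\nu$ by $G^{\Lambda',t}_\nu$. Its mass is bounded in $L$ by Step 4. Its limit points are $\theta$-positive, so by Step 2 they give $\Psi_\alpha$ a nonnegative integral.

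Let $F_\Lambda(t)$ be $-|\Lambda|^{-1}$ times the logarithm of the partition function of $S_t$. It is concave, and its derivative is the integral of $\Psi_\alpha$ against the spectral measure. Therefore
\[
t\int\Psi_\alpha\,dG^{\Lambda,0}_\nu\ge F_\Lambda(t)-F_\Lambda(0),\qquad
F_{\Lambda'}(t)-F_{\Lambda'}(0)\ge t\int\Psi_\alpha\,dG_\nu^{\Lambda',t}.
\]
By Step 4, $F_\Lambda$ and $F_{\Lambda'}$ have the same limit at $0$ and at $t$. Hence $\int\Psi_\alpha\,dG_\nu\ge0$, and $\alpha\to0$ proves the claim.

\emph{Step 4: the free energy does not depend on the shape.}
In this step constants may depend on everything except the volume. As reference measure take independent loops of the oscillator $\frac12|P|^2+\mu|Q|^2$. The rest of $S_t$, which we call the energy, consists of three nonnegative parts: the terms $\kappa\int|q_x|^p$, the bond terms, and a quadratic form with summable kernel. By the Gibbs variational principle, the free energy is the minimum of relative entropy plus mean energy. Testing with the reference measure shows that, in the Gibbs measure on either torus, the relative entropy per site and $\ev{\int|q_0|^p}$ are bounded.

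Take the marginal of the Gibbs measure of one large torus on a cube of side $m$. Put independent copies of it on a maximal regular array of disjoint cubes in another large torus, and reference loops on the remaining sites. Let the tori tend to infinity and then $m\to\infty$. Relative entropy with respect to a product measure is superadditive, so the entropy per site increases by at most $o(1)$. The energy per site changes by $o(1)$, because of the moment bound, the summability of the kernel, and $V(v-v')\le C(1+|v|^p+|v'|^p)$. So the limit superior of the free energy along either family of tori is at most its limit inferior along either family.

\emph{Step 5: conclusion.}
Let $0<|k|<1/10$; by symmetry we may assume $k_1=|k|$. Let $A$ be an open cube of sufficiently small side $\epsilon$ around $k$. Consider its translates by
\[
s_1e_1+\sum_{j\ge2}s_j(e_1-e_j),\qquad s_1\in2\epsilon\Z\cap[1,\tfrac54],\quad s_j\in2\epsilon\Z\cap[0,\tfrac1{8d}].
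\]
There are at least $c\epsilon^{-d}$ of them, they are disjoint, and they lie in $O$. Apply \eqref{axis} once, and then \eqref{diag} in each of the directions $e_1-e_j$. This shows that $G_\nu(A)\le C|k|^{-2}G_\nu(A')$ for each translate $A'$. Summation gives $G_\nu(A)\le C|k|^{-2}\epsilon^d\,G_\nu(O)$. Since $G_\nu(O)\le Cg_\nu$, the proposition follows.

\subsection*{Proof of Lemma \ref{atom}}

Let $\hat\chi_m(k)=|m^{-d}\sum_{x\in\{1,\dots,m\}^d}e^{ikx}|^2$, so that $\hat\chi_m(0)=1$ and $\int\hat\chi_m\,dk=m^{-d}$. Let $\chi$ be the space-time convolution with multiplier $\hat\chi=\hat\chi_m(k)\max(0,1-|\nu|)$. It is a product of Fej\'er kernels, hence a contraction on every $L^r$. The map $\mathcal Tq=q-\frac12\chi q$ affects only finitely many Fourier modes. A change of variables in these modes and Jensen's inequality give
\[
\ev{S(\mathcal Tq)-S(q)}\ge\log\det\mathcal T\ge-C\beta|\Lambda|m^{-d}.
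\]
We estimate the left side, divided by $\beta|\Lambda|$, term by term.

The kinetic term and the form $\kappa(1-K)$ are diagonal in Fourier space and do not increase. The term $\kappa|q|^p$ increases by at most $C_\mu\kappa$. The discrete gradient of the kernel $\chi$ has total mass at most $C/m$, so $\|\chi\eta\|_r\le C_{r,\mu}/m$. As $V$ is continuous and polynomially bounded, the bond terms change by a quantity which tends to zero as $m\to\infty$, uniformly in $L,\beta,\kappa$. Finally, the pinning term decreases by at least $\frac34\mu\sum_\nu\int\hat\chi\,dG_\nu$.

This bounds $\sum_{|\nu|\le1/2}\int\hat\chi_m\,dG_\nu$. The other frequencies contribute at most $Cm^{-d}$, by \eqref{high}. Thus $\int\hat\chi_m\,dG\le C_\mu\kappa+\epsilon_m$, where $\epsilon_m\to0$ does not depend on $L,\beta,\kappa$. Every limit point as in the statement therefore has mass at most $\epsilon_m$ at $k=0$, for every $m$.

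\subsection*{Proof of Lemma \ref{lower}}

Let $h_x(\tau)$ be real, smooth and periodic, and use the scalar product of $L^2(\Lambda\times[0,\beta])$. Differentiating the Cameron--Martin formula gives
\[
\ev{(h,q)\,\partial_hS}=(h,h),\qquad\ev{(\partial_hS)^2}=\ev{\partial_h^2S}\le(\dot h,\dot h)+C\,(h,(\Delta+\mu)h).
\]
The last step uses Proposition~\ref{basic}(iv) and $\kappa\le\mu^p$. Let $h$ be the real or the imaginary part of $a\,e^{i(kx+\nu\tau)}$, with a unit vector $a$. The Cauchy--Schwarz inequality yields $\ev{(h,q)^2}\ge c\,(h,h)/(\nu^2+\Delta(k)+\mu)$. Adding the two cases gives the claim.

\subsection*{Proof of Theorem \ref{main}}

(i) Put $b=\min(\beta,1)$ and fix $\mu$. Let $0<\kappa_j\to0$. Take $\beta_j=\beta$ if $\beta$ is finite, and $\beta_j\to\infty$ otherwise. We first show that
\begin{equation}\label{reg}
\limsup_j\ \limsup_L\ \ev{|q_0|^2}_{\beta_j,\mu,\kappa_j}\le C .
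\end{equation}
Choose subsequences which realize both upper limits, along which all $G_\nu$ converge as $L\to\infty$, and along which their sums then converge to a measure $G^\mu$. By \eqref{high}, the sum over $\nu$ commutes with the limit in $L$. The left side of \eqref{reg} is the total mass of $G^\mu$.

There is no mass at $k=0$, by Lemma~\ref{atom}. The mass in $|k|\ge1/10$ is at most $C\int\Delta\,dG^\mu\le C$, by Proposition~\ref{basic}(iv). On the remaining set, Proposition~\ref{ir} and \eqref{gsum} give $G^\mu\le C|k|^{-2}dk$. This proves \eqref{reg} for $d\ge3$.

If $\beta=\infty$, we split the frequencies at $1/T$. By \eqref{high}, \eqref{gsum}, Proposition~\ref{ir} and Theorem~\ref{slow}(i),
\begin{equation}\label{split}
G^\mu\le C\big(T+|k|^{-2}(\log T)^{-\gamma}\big)\,dk\qquad\text{on }0<|k|<1/10,
\end{equation}
for every $T\ge2$. On each dyadic shell take $T$ comparable to $1/|k|$. The density of $G^\mu$ is then at most $C|k|^{-1}+C|k|^{-2}|\log|k||^{-\gamma}$. As $\gamma>1$, this is integrable for $d=2$. So \eqref{reg} holds in all cases.

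Now we remove the auxiliary interaction. Let $f_L(\beta,\mu,\kappa)$ be the free energy per site, or the ground state energy per site if $\beta=\infty$. It is concave in $\mu$, and its derivative is the mean square displacement. By concavity in $\kappa$ and Proposition~\ref{basic}(iv),
\[
0\le f_L(\beta_j,\mu,\kappa)-f_L(\beta_j,\mu,0)\le C_\mu\kappa .
\]
If $E_0$ is the ground state energy and $\beta_j\ge1$, then $\Tr e^{-\beta_jH_\Lambda}\le e^{-(\beta_j-1)E_0}\Tr e^{-H_\Lambda}$. With \eqref{Z} this gives $0\le f_L(\infty,\mu,0)-f_L(\beta_j,\mu,0)\le C/\beta_j$. Hence, with errors $o(1)$ which vanish as $j\to\infty$ uniformly in large $L$,
\begin{align*}
\tfrac\mu2\,\omega_{L,\mu,\beta}(|Q_0|^2)&\le f_L(\beta,\mu,0)-f_L(\beta,\tfrac\mu2,0)\\
&=f_L(\beta_j,\mu,\kappa_j)-f_L(\beta_j,\tfrac\mu2,\kappa_j)+o(1)\ \le\ \tfrac\mu2\,\ev{|q_0|^2}_{\beta_j,\mu/2,\kappa_j}+o(1).
\end{align*}
So \eqref{reg}, applied at $\mu/2$, proves (i).

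(ii) We prove slightly more. Let $\omega$ be the limit of a net of finite volume Gibbs or ground states $\omega_\iota$ with $L\to\infty$, $\mu\to0$ and $\beta_\iota\to\beta$. Assume that $\kappa\le\mu^p$, $L\ge L_0(\mu)$ and $\omega_\iota(|Q_0|^2)\le C$. By (i), the limit points in the statement are of this form.

Proposition~\ref{basic} bounds $\omega_\iota(|P_0|^2)$ and all moments of the bond variables and of $\sqrt\mu\,Q_0$. For ground states these bounds follow by letting $\beta\to\infty$ in finite volume. Thus $\omega_\iota(\phi(f)^2)\le C_f$. For $B=i\lambda R(\lambda,f)-1$ this gives $\omega(BB^*)\le C_f\lambda^{-2}$. Hence $i\lambda\,\omega(R(\lambda,f)A)\to\omega(A)$ as $\lambda\to\infty$ for all $A\in\rsl$, which is equivalent to regularity by \cite[Prop.~4.5(iii)]{BG}. Invariance under $\Z^d$ is inherited from the tori.

The algebra of finitely many sites contains the compact operators, and its regular states are given by density matrices \cite[Thm.~5.4]{BG}. The local density matrices thus converge weakly to an operator of trace one, and therefore in trace norm. In particular $\omega(|Q_x|^2)\le C$, and $\omega(Q_x)=0$ by parity.

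The inequality \eqref{eeb}, or its ground state version, holds for $\omega_\iota$ and $H_\Lambda$. The operator $A^*[H,A]$ is a finite sum of Weyl operators, each multiplied by a momentum or by a continuous, polynomially bounded function of bond variables. Its expectations converge, by the moment bounds. The remaining terms of $A^*[H_\Lambda,A]$ have expectation $O(\sqrt\mu)$. The right side of \eqref{eeb} is lower semicontinuous and bounded below by $-\|A\|^2$. So $\omega$ satisfies \eqref{eeb} if $\beta<\infty$, and the ground state condition if $\beta=\infty$.

\subsection*{Proof of Theorem \ref{phonon}}

Take limit points of the Gibbs states of $H_\Lambda$ and of their displacement spectra, letting first $L\to\infty$, then $\kappa_j\to0$ and $\beta_j\to\infty$, and finally $\mu\to0$. By \eqref{reg} and the preceding argument we obtain a regular invariant ground state $\omega$ with $\omega(|Q_0|^2)<\infty$. The two-point functions of the bond variables converge. So the displacement spectrum of $\omega$ agrees with the limit of the $G^\mu$ away from $k=0$.

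By Theorem~\ref{slow}(ii), we may replace $(\log T)^{-\gamma}$ in \eqref{split} by $C_\varepsilon T^{-1+\varepsilon}$. Taking $T$ comparable to $1/|k|$ gives the upper bound. Summing Lemma~\ref{lower} over $\nu$ and letting $\beta_j\to\infty$ gives $G^\mu\ge c\,(\Delta(k)+\mu)^{-1/2}dk$, which gives the lower bound.

\subsection*{Proof of Proposition \ref{sharp}}

Apply Lemma~\ref{lower} with $\kappa=0$. For $\beta<\infty$ the term $\nu=0$ bounds the limit inferior from below by $c\beta^{-1}\int(\Delta+\mu)^{-1}dk$. For $\beta=\infty$ the sum over all frequencies gives the lower bound $c\int(\Delta+\mu)^{-1/2}dk$. As $\mu\to0$, the first integral diverges for $d\le2$ and the second for $d=1$.

\end{document}
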